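\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\Hyp{{\mathbb H}}
\newcommand\Sph{{\mathbb S}}
\newcommand\geo{\partial_\infty}
\newcommand\id{\operatorname{id}}
\newcommand\inte{\operatorname{int}}
\newcommand\ind{\operatorname{ind}}
\newcommand\sign{\operatorname{sign}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Isom{\operatorname{Isom}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Branched covers and rigidity of bent hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed totally geodesic submanifold of codimension two in a closed hyperbolic manifold $M$ of dimension $n\ge4$, and suppose that $\Sigma$ lies in the mirror of a reflection of $M$. We prove that no regular cover of $M$ branched along $\Sigma$ is homotopy equivalent to a hyperbolic manifold. For cyclic Gromov--Thurston covers along such a locus, the best previous result allowed one exceptional degree.

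The argument also gives Mostow rigidity for compact hyperbolic $n$-manifolds, $n\ge 4$, whose boundary is convex and bent along totally geodesic submanifolds.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $M$ be a closed connected hyperbolic $n$-manifold, and let $\Sigma\subseteq M$ be a non-empty closed embedded totally geodesic submanifold of codimension two, possibly disconnected. A \emph{branched cover} of $M$ along $\Sigma$ is a closed connected manifold $X$ with a map $X\to M$ that is a covering over $M\setminus\Sigma$, and has the form
$$(u,z)\mapsto (u,z^k),\qquad u\in\R^{n-2},\ z\in\C,$$
near each point above $\Sigma$. We call the cover \emph{uniform} if the local degree $k$ is at least $2$ and depends only on the component of $\Sigma$ below the point. A regular cover that branches somewhere is uniform, once we discard the components of $\Sigma$ over which it does not branch.

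A \emph{mirror} in $M$ is the union of the $(n-1)$-dimensional components of the fixed point set of an isometric involution of $M$. For instance, the double of a compact hyperbolic manifold along its totally geodesic boundary contains this boundary as a mirror.

Gromov and Thurston \cite{GT} used cyclic branched covers to construct negatively curved manifolds that carry no hyperbolic metric. Their work raised the question whether a branched cover can ever be hyperbolic when $n\ge4$. Hamenst\"adt \cite{Ha} conjectures that it cannot. Our main result proves this for uniform covers whose branch locus lies in a mirror.

\begin{theorem}\label{T:main}
Let $M$ be a closed hyperbolic $n$-manifold, $n\ge4$, and let $X$ be a uniform branched cover of $M$ along a totally geodesic submanifold $\Sigma$ contained in a mirror. Then $\pi_1(X)$ is not quasi-isometric to $\Hyp^n$.

In particular, $X$ is not homotopy equivalent to a closed hyperbolic manifold, and has no metric of constant curvature.
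\end{theorem}

There is no assumption on the degree, on the normal injectivity radius of $\Sigma$, or on the arithmeticity of $M$. The theorem is false for $n=3$, where $X$ is hyperbolic by geometrization. Its proof is completed in Section~\ref{s:covers}.

Following \cite{Ha}, we say that $\Sigma$ is \emph{special} if $M$ and $\Sigma$ are oriented, and $\Sigma$ lies in a component of a mirror and is null-homologous there. For each $d\ge2$ there is then a $d$-fold cyclic cover $M_d$ with local degree $d$ along $\Sigma$. The examples with Einstein metrics constructed by Hamenst\"adt and J\"ackel \cite{HJ} are of this form. It was shown in \cite[Theorem~2]{Ha} that at most one of the manifolds $M_d$ is hyperbolic. Theorem~\ref{T:main} shows that the exceptional degree does not exist.

\begin{corollary}\label{C:special}
If $n\ge4$ and $\Sigma$ is special, then $M_d$ admits no hyperbolic metric for any $d\ge2$.
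\end{corollary}

Behind these statements is a rigidity property of manifolds with boundary. A \emph{bent} hyperbolic $n$-manifold is a compact connected $n$-manifold with non-empty boundary that is locally isometric to the intersection of two closed half-spaces in $\Hyp^n$. The two half-spaces may coincide. So the boundary is convex, and it is totally geodesic away from a possibly empty collection of disjoint closed submanifolds of dimension $n-2$, the \emph{edges}. Along each edge there is a dihedral angle in $(0,\pi)$.

\begin{theorem}\label{T:bent}
Every homeomorphism between bent hyperbolic $n$-manifolds, $n\ge4$, is homotopic to an isometry.
\end{theorem}

The homeomorphism is not assumed to respect edges. Thus the edges and their angles are determined by the topology. In particular, a compact hyperbolic manifold with totally geodesic boundary has no second structure in which the boundary is bent. Kerckhoff and Storm \cite{KS} proved that the holonomy of such a manifold is infinitesimally rigid. As is pointed out in \cite[Section~5]{Ha}, their theorem leaves room for bent structures that cannot be reached by a deformation, and a hyperbolic metric on $M_d$ would produce one.

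We derive both theorems from the following statement. By a \emph{convex domain} we mean a closed convex set $K\subsetneq\Hyp^n$ with non-empty interior. An action is \emph{geometric} if it is isometric, properly discontinuous and cocompact. If a group acts geometrically on two convex domains $K$ and $K'$, then the orbit maps induce an equivariant homeomorphism $\geo K\to\geo K'$, the \emph{boundary map}.

\begin{theorem}\label{T:convex}
Suppose a group $G$ acts geometrically on convex domains $K$ and $K'$ in $\Hyp^n$, $n\ge4$, and that $\geo K$ is infinite. If there is an equivariant homeomorphism $\varphi\colon\partial K\to\partial K'$ that preserves the lengths of curves, then the boundary map is the restriction of a M\"obius transformation.
\end{theorem}

Some cases of Theorem~\ref{T:main} were known. Gromov and Thurston showed by a finiteness argument that only finitely many of the covers $M_d$ can be hyperbolic. When $M$ has a dihedral group of symmetries about $\Sigma$, one can also cut the manifolds into wedges and reassemble these so as to contradict Mostow rigidity; see \cite{GT}, \cite[Section~2]{Ka} and \cite{MST}. Some four-dimensional cases follow from the Einstein metrics of Fine and Premoselli \cite{FP}. With a single mirror, the bound of one exceptional degree was obtained in \cite{HJ} for degrees divisible by four, and in \cite{Ha} for all degrees. Our Lemma~\ref{L:bend} is a version of the construction of a bent manifold in these two papers. The new step is to compare this bent manifold directly with the one cut out of $M$.

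Theorem~\ref{T:convex} belongs to the circle of ideas around the Weyl problem. In dimension three, Schlenker \cite{Sc} proved rigidity for smooth strictly convex boundaries, and Dular and Schlenker \cite{DS} recently did so for convex cores. In higher dimensions Courtois and Kim \cite[Appendix]{CK} treat smooth boundaries by recovering the second fundamental form from the induced metric. This cannot be done for a bent boundary, because a single component can be bent further without changing its metric.

We use a count of fixed points instead. Matches between nearest point projections were counted by a fixed point index in the work of Luo, Luo, Rao and Zhao \cite{LLRZ} on convex hulls of countable sets in $\geo\Hyp^3$. The plan of bounding the number of fixed points by two and then forcing a third goes back to He and Schramm \cite{HS}. Our count works in every dimension, for a choice of orientation that depends on the parity of $n$, and a Borel--Cantelli argument keeps the fixed points away from the limit set.

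We do not prove the full conjecture of \cite{Ha}. Branch loci outside mirrors and non-uniform covers are not treated here, nor is the part of the conjecture that concerns Einstein metrics.

The paper is organized as follows. Section~\ref{s:convex} collects facts about convex sets and the two classical rigidity theorems that we use. The count of fixed points is carried out in Section~\ref{s:count}. In Section~\ref{s:isom} we deduce Theorem~\ref{T:convex}. The applications to bent manifolds and to branched covers occupy Sections~\ref{s:bent} and~\ref{s:covers}.

\section{Convex sets}\label{s:convex}

Throughout the paper $n\ge4$. We identify $\Hyp^n$ with the open unit ball in $\R^n$ by the Poincar\'e model, and write $d(x,y)$ for the hyperbolic and $|x-y|$ for the Euclidean distance. Isometries of $\Hyp^n$ are extended to the closed ball as M\"obius transformations.

If $K$ is a convex domain, then $\partial K$ denotes its boundary in $\Hyp^n$, and $\geo K\subseteq\Sph^{n-1}$ its boundary at infinity. We set
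$$\bar K=K\cup\geo K,\qquad bK=\partial K\cup\geo K.$$
In the Klein model $\bar K$ is a compact convex body with boundary $bK$. Hence every homeomorphism $bK\to bK'$ extends by coning to a homeomorphism $\bar K\to\bar K'$.

The nearest point projection $\pi_K\colon\Hyp^n\to K$ extends continuously to the closed unit ball. The extension is the identity on $\bar K$ and maps all other points into $\partial K$ \cite[Chapter~1]{EM}. The following estimates are standard.

\begin{lemma}\label{L:proj}
Let $K$ be a convex domain.
\begin{itemize}
\item[(i)] If a curve stays at distance at least $r$ from $K$, then $\pi_K$ multiplies its length by at most $1/\cosh r$.
\item[(ii)] Let $z,w\in\Hyp^n$ have distances $r,r'$ from $K$, and suppose that $s=d(\pi_K(z),\pi_K(w))\ge1$. Then
$$r+r'+s-C_0\le d(z,w)\le r+r'+s,$$
where $C_0$ is an absolute constant.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z,w,r,r',s$ be as in (ii), but with any $s>0$. In the hyperboloid model write
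$$z=a\cosh r+u\sinh r,\qquad w=b\cosh r'+v\sinh r',$$
where $a=\pi_K(z)$, $b=\pi_K(w)$, and $u,v$ are unit tangent vectors at $a,b$ that make angles of at least $\pi/2$ with the segment $[a,b]$. Then $\langle u,b\rangle\le0$ and $\langle v,a\rangle\le0$. The components of $u$ and $v$ along the segment have non-positive product, so $\langle u,v\rangle\le1$. It follows that
\begin{align*}
\cosh d(z,w)=-\langle z,w\rangle&\ge\cosh r\cosh r'\cosh s-\sinh r\sinh r'\\
&\ge1+\cosh r\cosh r'\,(\cosh s-1).
\end{align*}
Letting $w$ approach $z$ gives (i). For $s\ge1$ we obtain the lower bound in (ii). The upper bound is the triangle inequality.
\end{proof}

The \emph{hull} of a closed set $A\subseteq\Sph^{n-1}$ with at least two points is the smallest closed convex set containing all geodesics with both ends in $A$.

\begin{lemma}\label{L:hull}
Let $C\subseteq\Hyp^n$ be a closed convex set such that $\geo C$ has at least two points. If the hull of $\geo C$ contains the relative boundary of $C$, then it is equal to $C$.
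\end{lemma}

\begin{proof}
Through a point $x\in C$ draw a geodesic in the subspace spanned by $C$. Its intersection with $C$ is an interval, each end of which lies in $\geo C$ or in the relative boundary of $C$. So this interval lies in the hull.
\end{proof}

The lemma applies first to a convex subset of a hyperplane bounded by complete subspaces of dimension $n-2$. It then applies to a convex domain whose boundary is a union of such sets. We will use both cases.

Boundary maps are defined in the same way for geometric actions on any two proper $\mathrm{CAT}(-1)$ spaces. We need Mostow's theorem \cite{Mo} and the theorem of Sullivan and Tukia \cite{Tu} in the following forms; see \cite[Chapters~23 and~24]{DK}.

\begin{theorem}\label{T:Mostow}
If a group acts geometrically on $\Hyp^m$, $m\ge3$, in two ways, then the boundary map is a M\"obius transformation. In particular, a homotopy equivalence between closed hyperbolic $m$-manifolds is homotopic to an isometry.
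\end{theorem}

\begin{theorem}\label{T:Tukia}
A finitely generated group that is quasi-isometric to $\Hyp^m$, $m\ge3$, acts geometrically on $\Hyp^m$.
\end{theorem}

\section{Counting fixed points}\label{s:count}

No group appears in this section. Let $K$ and $K'$ be convex domains. We call a homeomorphism $\Phi\colon\bar K\to\bar K'$ \emph{admissible} if $\Phi(\partial K)=\partial K'$ and $\Phi|\partial K$ preserves the lengths of curves. Then $\Phi(\geo K)=\geo K'$, and $\Phi^{-1}$ is also admissible. We set $\sign\Phi=1$ if $\Phi$ preserves the orientation of $\R^n$ on $\inte K$, and $\sign\Phi=-1$ otherwise. We study the map
$$h_\Phi=\Phi^{-1}\circ\pi_{K'}.$$

\begin{lemma}\label{L:attract}
Let $\Phi$ be admissible, and let $z\in\Hyp^n$ be a fixed point of $h_\Phi$ at distance $r>0$ from $K'$. Let $D$ be a closed hyperbolic ball centered at $z$ with radius in $(0,r/2]$. Then $h_\Phi(D)\subseteq\inte D$, and $z$ is the only fixed point of $h_\Phi$ in $D$.
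\end{lemma}

\begin{proof}
By Lemma~\ref{L:proj}, the projection $\pi_{K'}$ sends a geodesic segment in $D$ to a curve in $\partial K'$ that is shorter by a factor of at least $\cosh(r/2)$. The map $\Phi^{-1}$ does not change the length of this curve. So $h_\Phi$ is Lipschitz on $D$ with a constant less than $1$.
\end{proof}

Let $U\subseteq\R^n$ be open and bounded, and let $h\colon\bar U\to\R^n$ be continuous with no fixed point on $\partial U$. The fixed point index is the Brouwer degree
$$\ind(h,U)=\deg(\id-h,U,0);$$
see \cite[Chapter~1]{De}. It is additive over disjoint open subsets of $U$ that contain all the fixed points. If $U$ is a Euclidean ball and $h(\bar U)\subseteq U$, then $\ind(h,U)=1$.

\begin{proposition}\label{P:count}
Let $\Phi\colon\bar K\to\bar K'$ be admissible. Suppose that $\Phi$ has no fixed point in $bK$, and that $\sign\Phi=(-1)^{n-1}$. Then $h_\Phi$ has at most two fixed points in $\Hyp^n\setminus K'$.
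\end{proposition}

\begin{proof}
Write $h=h_\Phi$. Extend $h$ continuously to the closure of $U=\{x\in \R^n:|x|<2\}$ by setting $h(x)=h(x/|x|)$ for $|x|\ge1$. All values of $h$ lie in the closed unit ball, and so $\ind(h,U)=1$.

On $\bar K'$ we have $h=\Phi^{-1}$, so there is no fixed point in $bK'$. A point outside $\bar K'$ is mapped into $\Phi^{-1}(\partial K')=\partial K\subseteq\Hyp^n$. Hence every fixed point outside $\bar K'$ lies in $\Hyp^n$. These fixed points form a compact set, which is discrete by Lemma~\ref{L:attract}. Let $N'$ be their number. Hyperbolic balls are Euclidean balls, so Lemma~\ref{L:attract} also shows that each of these points has index $1$. By additivity,
\begin{equation}\label{E:one}
1=\ind(\Phi^{-1},\inte K')+N'.
\end{equation}
The same argument applies to $\Phi^{-1}$. If $N\ge0$ denotes the number of fixed points of $\Phi\circ\pi_K$ in $\Hyp^n\setminus K$, then
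\begin{equation}\label{E:two}
1=\ind(\Phi,\inte K)+N.
\end{equation}

Now $(\id-\Phi^{-1})\circ\Phi=-(\id-\Phi)$ on $\bar K$. Taking degrees at $0$, we obtain
$$\sign\Phi\cdot\ind(\Phi^{-1},\inte K')=(-1)^n\ind(\Phi,\inte K).$$
Since $\sign\Phi=(-1)^{n-1}$, the two indices are opposite. Adding \eqref{E:one} and \eqref{E:two} gives $N+N'=2$, and so $N'\le2$.
\end{proof}

\section{Convex domains with isometric boundaries}\label{s:isom}

In this section $G$, $K$, $K'$ and $\varphi$ are as in Theorem~\ref{T:convex}, and $f\colon\geo K\to\geo K'$ is the boundary map. An isometry of a convex domain extends uniquely to $\Hyp^n$. For $g\in G$ we write $g$ and $g'$ for the isometries of $\Hyp^n$ given by the actions on $K$ and on $K'$. Their translation lengths are denoted by $\ell(g)$ and $\ell'(g)$. After moving the two domains we may assume that $0\in K\cap K'$.

The sets $\geo K$ and $\geo K'$ are the limit sets of the two actions. They are infinite, so $G$ is non-elementary. An element of infinite order is loxodromic in both actions, and $f$ matches its attracting fixed points as well as its repelling ones. Neither limit set is all of $\Sph^{n-1}$. The Poincar\'e series of a discrete group with this property converges at the exponent $n-1$ \cite[Section~1.6]{Ni}. So if
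$$\delta_g=e^{-d(0,g(0))}+e^{-d(0,g'(0))},$$
then
\begin{equation}\label{E:series}
\sum_{g\in G}\delta_g^{\,n-1}<\infty.
\end{equation}

Since $\varphi$ is equivariant and $\partial K/G$ is compact, $\varphi$ is at bounded distance from the quasi-isometry $K\to K'$ given by the orbit maps. Hence $\varphi$ and $f$ together form a continuous bijection $bK\to bK'$. We extend it to an admissible homeomorphism $\Phi\colon\bar K\to\bar K'$.

For every $\gamma\in\Isom(\Hyp^n)$ the homeomorphism
$$\Phi_\gamma=\Phi\circ\gamma^{-1}\colon\gamma(\bar K)\to\bar K'$$
is admissible, and $h_{\Phi_\gamma}=\gamma\circ h_\Phi$. We first show that Proposition~\ref{P:count} is available for almost every $\gamma$ with the appropriate orientation.

\begin{lemma}\label{L:generic}
For almost every $\gamma\in\Isom(\Hyp^n)$ with respect to Haar measure, $\gamma(p)\ne\Phi(p)$ for all $p\in bK$.
\end{lemma}

\begin{proof}
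First consider points $p$ in a compact subset $A$ of $\partial K$. Since $\partial K$ is locally a Lipschitz graph, for small $\delta>0$ we can cover $A$ by $O(\delta^{1-n})$ sets of diameter at most $\delta$ in the path metric of $\partial K$. Their images under $\varphi$ have diameter at most $\delta$ as well. Choose a point $p_i$ in each of the sets. If $\gamma(p)=\varphi(p)$ for some $p\in A$, then $d(\gamma(p_i),\varphi(p_i))\le2\delta$ for some $i$. For fixed $i$ the isometries with this property form a set of measure $O(\delta^n)$. The total measure is $O(\delta)$, and we let $\delta\to0$.

Now consider points at infinity. Fix a compact set $Q\subseteq\Isom(\Hyp^n)$ that is invariant under left multiplication by $\mathrm O(n)$. Its elements are uniformly Lipschitz on the closed unit ball in the Euclidean metric.

Let $\xi\in\geo K$. The ray $[0,\xi)$ lies in $K$, so there are infinitely many $g\in G$ for which $g(0)$ is within a fixed distance of this ray. By the stability of quasi-geodesics, $g'(0)$ is then within a fixed distance of $[0,f(\xi))$. For these $g$ we have
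$$|g(0)-\xi|+|g'(0)-f(\xi)|\le C_1\delta_g,$$
where $C_1$ does not depend on $\xi$ or $g$. Consequently, if $\gamma\in Q$ and $\gamma(\xi)=f(\xi)$, then $\gamma$ belongs to infinitely many of the sets
$$Z_g=\{\gamma\in Q:|\gamma(g(0))-g'(0)|\le C_2\delta_g\},$$
where $C_2$ depends only on $C_1$ and $Q$.

If $x,y\in\R^n$ and $|y|\ge1/2$, then the set of $T\in\mathrm O(n)$ with $|T(x)-y|\le\delta$ has measure $O(\delta^{n-1})$, uniformly in $x$ and $y$. We have $|g'(0)|\ge1/2$ for all but finitely many $g$. Averaging over the left translates of $Z_g$ by $\mathrm O(n)$, we see that $Z_g$ has measure $O(\delta_g^{\,n-1})$. By \eqref{E:series} and the Borel--Cantelli lemma, almost no $\gamma\in Q$ belongs to infinitely many $Z_g$.

The lemma follows, because countably many sets $A$ and $Q$ exhaust $\partial K$ and $\Isom(\Hyp^n)$.
\end{proof}

Next we show that a difference in translation lengths would produce three fixed points.

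\begin{proposition}\label{P:lengths}
We have $\ell(g)=\ell'(g)$ for all $g\in G$.
\end{proposition}

\begin{proof}
Suppose not. By symmetry we may assume that $\ell(g)>\ell'(g)$ for some $g$. Then $g$ has infinite order. Since $G$ is non-elementary, $g$ has conjugates $g_1,g_2,g_3$ with distinct attracting fixed points. Fix $p\in\partial K$, and for a large integer $m$ set
$$p_i=g_i^m(p),\qquad q_i=\varphi(p_i)=(g_i')^m(\varphi(p)).$$
As $m\to\infty$, the points $p_i$ tend to three distinct points at infinity, and so do the points $q_i$. Hence for $i\ne j$,
\begin{equation}\label{E:dist}
d(p_i,p_j)=2m\ell(g)+O(1),\qquad d(q_i,q_j)=2m\ell'(g)+O(1).
\end{equation}

Choose a supporting hyperplane of $K'$ at $q_i$. Let $c_i\colon[0,\infty)\to\Hyp^n$ be the unit speed ray from $q_i$ that is orthogonal to this hyperplane and points away from $K'$. Then $c_i(r)$ has distance $r$ from $K'$, and $\pi_{K'}(c_i(r))=q_i$. Put $a=m(\ell(g)-\ell'(g))$. For $t=(t_1,t_2,t_3)\in[-a,a]^3$ and $i<j$ define
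$$u_{ij}(t)=d\big(c_i(a+t_i),c_j(a+t_j)\big)-d(p_i,p_j).$$
Lemma~\ref{L:proj}(ii) and \eqref{E:dist} give $u_{ij}(t)=t_i+t_j+O(1)$, uniformly in $t$ and in large $m$.

The linear map $L(t)=(t_1+t_2,\,t_1+t_3,\,t_2+t_3)$ is invertible. With $u=(u_{12},u_{13},u_{23})$, the continuous map $t\mapsto t-L^{-1}(u(t))$ therefore takes values in a cube $[-C,C]^3$ that does not depend on $m$. Take $m$ so large that $a>C$. By Brouwer's theorem this map has a fixed point $t\in[-C,C]^3$, and then $u(t)=0$. In other words, the points $z_i=c_i(a+t_i)$ lie outside $K'$ and satisfy $d(z_i,z_j)=d(p_i,p_j)$.

So there is an isometry $\gamma_0$ of $\Hyp^n$ with $\gamma_0(p_i)=z_i$ for $i=1,2,3$. The points $z_i$ lie in a hyperplane. Composing $\gamma_0$ with the reflection in this hyperplane if necessary, we arrange that $\sign\Phi_{\gamma_0}=(-1)^{n-1}$. Moreover,
$$h_{\Phi_{\gamma_0}}(z_i)=\gamma_0(\varphi^{-1}(q_i))=z_i.$$
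By Lemma~\ref{L:attract} there are three disjoint closed balls $D_i\subseteq\Hyp^n\setminus K'$ such that $\gamma_0\circ h_\Phi$ maps $D_i$ into $\inte D_i$. The same holds for $\gamma\circ h_\Phi$ whenever $\gamma$ is close to $\gamma_0$. Thus $h_{\Phi_\gamma}$ has a fixed point in each $D_i$.

By Lemma~\ref{L:generic} we can choose such a $\gamma$, with the orientation of $\gamma_0$, for which $\Phi_\gamma$ has no fixed point in $\gamma(bK)$. This contradicts Proposition~\ref{P:count}.
\end{proof}

It remains to pass from lengths to cross-ratios. This step is well known (compare \cite{Ot}), and we include the short computation.

\begin{proof}[Proof of Theorem~\ref{T:convex}]
Represent isometries by matrices in $\mathrm O(n,1)$, and identify $\xi\in\Sph^{n-1}$ with the null vector $(\xi,1)$. Then $\langle\xi,\eta\rangle=-|\xi-\eta|^2/2$. An isometry $A$ with translation length $\ell(A)$ has the eigenvalue $e^{\ell(A)}$, and its other eigenvalues have modulus at most $1$. So $|\tr A-e^{\ell(A)}|\le n$. If $g$ is loxodromic with attracting and repelling fixed points $g^+$ and $g^-$, then $e^{-m\ell(g)}g^m$ converges as $m\to\infty$ to the projection
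$$x\mapsto\frac{\langle x,g^-\rangle}{\langle g^+,g^-\rangle}\,g^+.$$
For two elements $g,k\in G$ of infinite order, we take the trace of the product of the two projections and obtain
$$\lim_{m\to\infty}e^{\ell(g^mk^m)-m\ell(g)-m\ell(k)}
=\bigg(\frac{|g^+-k^-|\,|k^+-g^-|}{|g^+-g^-|\,|k^+-k^-|}\bigg)^2.$$
The same formula holds for the second action. By Proposition~\ref{P:lengths}, the map $f$ preserves the cross-ratio on the right.

The pairs $(g^+,g^-)$ are dense in $\geo K\times\geo K$, so $f$ preserves all cross-ratios. After composing with M\"obius transformations on both sides, we may assume that $f$ is defined at, and fixes, the point $\infty$ of $\Sph^{n-1}=\R^{n-1}\cup\{\infty\}$. Then $f$ preserves ratios of Euclidean distances, and hence is the restriction of a similarity of $\R^{n-1}$.
\end{proof}

\section{Bent manifolds}\label{s:bent}

The universal cover of a compact hyperbolic manifold with locally convex boundary develops isometrically onto a convex domain \cite[Section~I.1.4]{CEG}. For a bent manifold this domain is a convex polyhedron $K$ whose faces of codimension two, if there are any, are complete subspaces. By Lemma~\ref{L:hull}, $K$ is the hull of $\geo K$. In particular, $\geo K$ is not contained in a round $(n-2)$-sphere, and it is infinite because it contains the boundary at infinity of a subspace of dimension $n-2$.

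\begin{proof}[Proof of Theorem~\ref{T:bent}]
Let $u\colon N\to N'$ be a homeomorphism between bent manifolds with universal covers $K$ and $K'$. We identify their fundamental groups by means of $u$, and call the group $G$.

Two half-hyperplanes with a common boundary form a copy of $\Hyp^{n-1}$ in the path metric. So the components of $\partial N$ and $\partial N'$ are closed hyperbolic manifolds of dimension $n-1\ge3$ in their path metrics. By Theorem~\ref{T:Mostow}, $u|\partial N$ is homotopic to an isometry $\partial N\to\partial N'$ for these metrics. Lift this homotopy, starting from an equivariant lift of $u$. It ends at an equivariant map $\varphi\colon\partial K\to\partial K'$ that is a local isometry for the path metrics. This map is a covering and is homotopic to a homeomorphism. Hence it is a homeomorphism.

By Theorem~\ref{T:convex}, the boundary map is the restriction of an isometry $\gamma$ of $\Hyp^n$. Taking hulls, we see that $\gamma(K)=K'$. For $g\in G$ the isometries $\gamma\circ g$ and $g'\circ\gamma$ agree on $\geo K$. Since this set is not contained in a round $(n-2)$-sphere, they are equal. So $\gamma$ descends to an isometry $N\to N'$. The geodesic homotopy in $K'$ between $\gamma$ and the lift of $u$ is equivariant, and descends to the required homotopy.
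\end{proof}

\section{Branched covers}\label{s:covers}

Let $M=\Hyp^n/\Gamma$, $\Sigma$ and $X$ be as in Theorem~\ref{T:main}. Let $\sigma$ be an isometric involution of $M$ whose mirror $H$ contains $\Sigma$. The preimage $\tilde H$ of $H$ in $\Hyp^n$ is a locally finite union of disjoint hyperplanes. The preimage $\tilde\Sigma$ of $\Sigma$ is a locally finite union of disjoint subspaces of codimension two, which we call \emph{edges}. Each edge $e$ lies in $\tilde H$ and carries a local degree $k(e)\ge2$.

Let $\hat\Gamma$ be the group of all lifts of $\id_M$ and $\sigma$ to $\Hyp^n$. It contains the reflections in the hyperplanes of $\tilde H$. Since $\sigma$ fixes $\Sigma$ pointwise, $\hat\Gamma$ permutes the edges and preserves their local degrees.

Let $K$ be the closure of a component of $\Hyp^n\setminus\tilde H$, chosen so that $\partial K$ contains an edge. This is a convex domain bounded by disjoint hyperplanes, and its stabilizer $G$ in $\hat\Gamma$ acts on it geometrically. The closures of the components of $\partial K\setminus\tilde\Sigma$ are called \emph{faces}. Each edge in $\partial K$ belongs to exactly two faces, which we call \emph{adjacent}. Note that adjacent faces lie in the same hyperplane. By Lemma~\ref{L:hull}, every face is the hull of its boundary at infinity.

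Let $Y$ be the universal cover of $X$, with the branched covering $q\colon Y\to\Hyp^n$ and the path metric pulled back by $q$. Near a point above an edge $e$, the metric is
\begin{equation}\label{E:cone}
dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,ds^2_{e},\qquad\theta\in\R/2\pi k(e)\Z,
\end{equation}
and $q$ reduces $\theta$ modulo $2\pi$. All cone angles exceed $2\pi$, so $Y$ is a proper $\mathrm{CAT}(-1)$ space; see \cite{GT}, \cite[Section~2]{SV}, and the Cartan--Hadamard theorem in \cite[Chapter~II.4]{BH}.

\begin{lemma}\label{L:lift}
The lifts of the elements of $\hat\Gamma$ to $Y$ form a group $\Delta$ that acts geometrically on $Y$. The domain $K$ lifts isometrically to $Y$, and the stabilizer of the lift in $\Delta$ projects isomorphically onto $G$.
\end{lemma}

\begin{proof}
Put $Y_0=Y\setminus q^{-1}(\tilde\Sigma)$. Since $Y$ is simply connected, $\pi_1(Y_0)$ is normally generated by meridians of the branch locus. As the cover is uniform, the covering $Y_0\to\Hyp^n\setminus\tilde\Sigma$ corresponds to the normal subgroup generated by the $k(e)$-th powers of the meridians of the edges $e$. This subgroup is invariant under $\hat\Gamma$. So each $g\in\hat\Gamma$ has a unique lift to $Y_0$ that takes a given point $y$ to a given point above $g(q(y))$. The lifts extend to isometries of the completion $Y$.

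The group $\Delta$ contains $\pi_1(X)$, so its action is cocompact. The orbit of a point $y\in Y_0$ is the preimage of a finite subset of $X$, and the stabilizer of $y$ is finite. Hence the action is properly discontinuous.

The set $\inte K$ is convex and misses $\tilde\Sigma$, so $q$ has a section over it. This section is $1$-Lipschitz and extends to $K$. It is an isometric embedding, because $q$ is $1$-Lipschitz. By uniqueness of lifts, each element of $G$ has exactly one lift that preserves the image of the section.
\end{proof}

From now on we regard $K$ also as a convex subset of $Y$, and $G$ as a subgroup of $\Delta$. Let $F$ be a face, and let $P$ be the hyperplane of $\tilde H$ that contains it. The reflection in $P$ has a unique lift $r_F\in\Delta$ that fixes $F$ pointwise, and $r_F$ is an involution. We call its fixed point set $W_F\subseteq Y$ the \emph{wall} of $F$.

\begin{lemma}\label{L:walls}
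The walls have the following properties.
\begin{itemize}
\item[(i)] $W_F$ is convex and isometric to $\Hyp^{n-1}$, and its stabilizer in $\Delta$ acts on it geometrically. The fixed point set of $r_F$ in $\geo Y$ is $\geo W_F$.
\item[(ii)] There is a closed convex set $A_F\supseteq K$ such that
$$A_F\cup r_F(A_F)=Y,\qquad A_F\cap r_F(A_F)=W_F.$$
The corresponding identities hold for the boundaries at infinity.
\item[(iii)] $\bigcap_F\geo A_F=\geo K$.
\item[(iv)] If $F$ and $F'$ are adjacent, then $\geo W_F\ne\geo W_{F'}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The wall is convex, because geodesics in $Y$ are unique. Near a fixed point in $Y_0$ the map $r_F$ is a hyperbolic reflection. Near a fixed point above an edge $e$, choose the coordinates \eqref{E:cone} so that $q^{-1}(P)$ is given by $\theta\in\pi\Z$. Then $r_F$ has the form $\theta\mapsto2\pi j-\theta$ for an integer $j$, and it fixes the two half-hyperplanes $\theta=\pi j$ and $\theta=\pi j+\pi k(e)$. So $W_F$ is a locally flat hypersurface that is locally isometric to $\Hyp^{n-1}$. It is complete and contractible, and hence isometric to $\Hyp^{n-1}$.

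Only finitely many elements of $\Delta$ fix a point in a given compact set. So the translates of $W_F$ form a locally finite family, and the stabilizer of $W_F$ acts cocompactly on it. If $r_F$ fixes $\xi\in\geo Y$, then it fixes the ray from a point of $W_F$ to $\xi$, and so $\xi\in\geo W_F$. The converse is clear.

(ii) As a connected closed hypersurface in a simply connected manifold, $W_F$ separates $Y$ into two components. The local description shows that $r_F$ interchanges them. The set $\inte K$ misses $q^{-1}(P)\supseteq W_F$. Let $A_F$ be the closure of the component that contains it. A geodesic with ends in $A_F$ could leave this set only between two points of the convex set $W_F$. So $A_F$ is convex. If $\xi$ lies in both $\geo A_F$ and $\geo(r_F(A_F))$, then the ray from a point of $W_F$ to $\xi$ lies in both sets, and hence in $W_F$.

(iii) Near a point of a face $F$ that is not on an edge, $K$ coincides with $A_F$. Near a point of an edge $e=F\cap F'$, choose coordinates in which $K$ is given by $0\le\theta\le\pi$, with $F$ at $\theta=0$ and $F'$ at $\theta=\pi$. Write $k=k(e)$. Then $A_F$ is given by $0\le\theta\le\pi k$, and $A_{F'}$ by $\pi-\pi k\le\theta\le\pi$. So $K$ coincides with $A_F\cap A_{F'}$ near this point. If $\xi\in\geo Y\setminus\geo K$, then the ray from a point of $\inte K$ to $\xi$ leaves $K$. At that moment it also leaves some $A_F$. By convexity, $\xi\notin\geo A_F$. The other inclusion is clear.

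(iv) In the same coordinates $W_F$ consists of the half-hyperplanes $\theta=0$ and $\theta=\pi k$. Since $k\ge2$, it does not contain $F'$. So $W_F\ne W_{F'}$. Each wall is the union of the geodesics joining its points at infinity, and the claim follows.
\end{proof}

A hyperbolic structure on $X$ would now bend $K$ along all of its edges, while keeping the faces rigid.

\begin{lemma}\label{L:bend}
Suppose $\pi_1(X)$ is quasi-isometric to $\Hyp^n$. Then $G$ acts geometrically on a convex domain $K'\subseteq\Hyp^n$, and there is an equivariant homeomorphism $\varphi\colon\partial K\to\partial K'$ with the following properties.
\begin{itemize}
\item[(i)] $\varphi$ preserves the lengths of curves.
\item[(ii)] For each face $F$, the set $\varphi(F)$ is the hull of the image of $\geo F$ under the boundary map.
\item[(iii)] The images of adjacent faces span different hyperplanes.
\end{itemize}
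\end{lemma}

\begin{proof}
The groups $\pi_1(X)$ and $\Delta$ are both quasi-isometric to $Y$. By Theorem~\ref{T:Tukia} there is a geometric action $\rho$ of $\Delta$ on $\Hyp^n$. Let $f\colon\geo Y\to\Sph^{n-1}$ be the boundary map.

Fix a face $F$. The isometry $\rho(r_F)$ has finite order, and its fixed point set in $\Sph^{n-1}$ is the topological $(n-2)$-sphere $f(\geo W_F)$. So it is the reflection in a hyperplane $P_F$ with $\geo P_F=f(\geo W_F)$. By the stability of quasi-geodesics, the quasi-isometry $Y\to\Hyp^n$ given by the orbit maps takes $W_F$ to a set at finite Hausdorff distance from $P_F$. Hence the stabilizer of $W_F$ acts geometrically on both $W_F$ and $P_F$. Since $n-1\ge3$, Theorem~\ref{T:Mostow} gives an isometry
$$j_F\colon W_F\to P_F$$
whose boundary values are $f|\geo W_F$.

If $e=F\cap F'$ is an edge, then $j_F|e$ and $j_{F'}|e$ are isometric embeddings of $\Hyp^{n-2}$ with the same boundary values. They agree, because $n-2\ge2$. So we can define $\varphi\colon\partial K\to\Hyp^n$ by $\varphi|F=j_F|F$. The maps $j_F$ are determined by their boundary values, and therefore $\varphi$ is $G$-equivariant. The set $\varphi(F)$ is the hull of $f(\geo F)$. By Lemma~\ref{L:walls}(iv) we have $P_F\ne P_{F'}$ for adjacent faces, which gives (iii).

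By Lemma~\ref{L:walls}(ii), the complement of $\geo P_F$ in $\Sph^{n-1}$ is the disjoint union of two relatively closed sets, namely $f(\geo A_F)\setminus\geo P_F$ and its image under $\rho(r_F)$. These must be the two open balls bounded by $\geo P_F$. So $f(\geo A_F)=\geo D_F$ for a closed half-space $D_F$ bounded by $P_F$. Define
$$K'=\bigcap_F D_F.$$
This is a closed convex set that is invariant under $\rho(G)$. We claim that
\begin{equation}\label{E:facet}
K'\cap P_F=\varphi(F)
\end{equation}
for each face $F$. Indeed, $f(\geo F)\subseteq f(\geo K)\subseteq\geo D_{F'}$ for every face $F'$, and so $\varphi(F)\subseteq K'$. Conversely, let $e$ be an edge of $F$, and let $F'$ be the other face containing it. The distinct hyperplanes $P_F$ and $P_{F'}$ both contain $\varphi(e)$. So $P_F\cap D_{F'}$ is the half-space of $P_F$ that is bounded by $\varphi(e)$ and contains $\varphi(F)$. The intersection of these half-spaces over all edges $e$ of $F$ is $\varphi(F)$. This proves \eqref{E:facet}.

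The set $K'$ contains the images of two adjacent faces, so it has non-empty interior. Distinct faces have distinct boundaries at infinity, and hence distinct images under $\varphi$. The same holds for distinct edges. By \eqref{E:facet} the hyperplanes $P_F$ are therefore distinct. They form a locally finite family, because the reflections in them belong to the discrete group $\rho(\Delta)$.

Thus $K'$ is a convex polyhedron whose facets are the sets $\varphi(F)$. Its only other proper faces are the complete subspaces $\varphi(e)$. The relative interiors of the proper faces of a convex polyhedron partition its boundary. It follows that $\varphi$ is a bijection onto $\partial K'$. It is an isometry on each face, and the faces form locally finite families on both sides. So $\varphi$ is a homeomorphism that preserves the lengths of curves.

Finally, Lemma~\ref{L:walls}(iii) gives
$$\geo K'=\bigcap_F\geo D_F=f(\geo K),$$
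and by Lemma~\ref{L:hull} the domain $K'$ is the hull of this set. Since $G$ acts geometrically on the convex set $K\subseteq Y$, its orbit maps into $\Hyp^n$ under $\rho$ are quasi-isometric embeddings, with limit set $f(\geo K)$. So $\rho(G)$ is convex cocompact, and it acts geometrically on $K'$. The boundary map is $f|\geo K$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that $\pi_1(X)$ is quasi-isometric to $\Hyp^n$, and let $K'$ and $\varphi$ be as in Lemma~\ref{L:bend}. We view $K$ again as a convex domain in $\Hyp^n$. Its boundary contains a hyperplane, so $\geo K$ is infinite. By Theorem~\ref{T:convex}, the boundary map $\geo K\to\geo K'$ is the restriction of an isometry $\gamma$ of $\Hyp^n$. Lemma~\ref{L:bend}(ii) shows that $\varphi(F)=\gamma(F)$ for each face $F$.

Two adjacent faces of $K$ lie in one hyperplane, and hence so do their images under $\gamma$. This contradicts Lemma~\ref{L:bend}(iii), and proves the first assertion.

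A closed hyperbolic manifold homotopy equivalent to $X$ would have dimension $n$, and its fundamental group would be quasi-isometric to $\Hyp^n$. So there is no such manifold. Metrics of constant non-negative curvature on $X$ are excluded as well, since $\pi_1(X)$ acts geometrically on $Y$ and is therefore a non-elementary hyperbolic group.
\end{proof}

Corollary~\ref{C:special} is the case $X=M_d$. The conclusion of Theorem~\ref{T:main} also holds if only the preimage of $\Sigma$ in some finite cover $M'$ of $M$ lies in a mirror. To see this, apply the theorem to a component of the pull-back of $X$ to $M'$, which is a finite unbranched cover of $X$.

\begin{thebibliography}{LLRZ}

\bibitem[BH]{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\bibitem[CEG]{CEG} R.~D.~Canary, D.~B.~A.~Epstein and P.~Green, \emph{Notes on notes of Thurston}, in: Analytical and geometric aspects of hyperbolic space, London Math. Soc. Lecture Note Ser. 111, Cambridge Univ. Press, 1987, 3--92.

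\bibitem[CK]{CK} G.~Courtois and I.~Kim, \emph{Isospectral finiteness on convex cocompact hyperbolic $3$-manifolds}, arXiv:1612.04594.

\bibitem[De]{De} K.~Deimling, \emph{Nonlinear functional analysis}, Springer, Berlin, 1985.

\bibitem[DK]{DK} C.~Dru\c{t}u and M.~Kapovich, \emph{Geometric group theory}, Amer. Math. Soc. Colloq. Publ. 63, Amer. Math. Soc., 2018.

\bibitem[DS]{DS} B.~Dular and J.-M.~Schlenker, \emph{Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core}, arXiv:2612.00396.

\bibitem[EM]{EM} D.~B.~A.~Epstein and A.~Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, in: Analytical and geometric aspects of hyperbolic space, London Math. Soc. Lecture Note Ser. 111, Cambridge Univ. Press, 1987, 113--253.

\bibitem[FP]{FP} J.~Fine and B.~Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020), 991--1038.

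\bibitem[GT]{GT} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987), 1--12.

\bibitem[Ha]{Ha} U.~Hamenst\"adt, \emph{The geometry of branched coverings of hyperbolic manifolds}, arXiv:2605.01027.

\bibitem[HJ]{HJ} U.~Hamenst\"adt and F.~J\"ackel, \emph{Negatively curved Einstein metrics on Gromov--Thurston manifolds}, arXiv:2411.12956.

\bibitem[HS]{HS} Z.-X.~He and O.~Schramm, \emph{Fixed points, Koebe uniformization and circle packings}, Ann. of Math. 137 (1993), 369--406.

\bibitem[Ka]{Ka} M.~Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007), 1777--1830.

\bibitem[KS]{KS} S.~P.~Kerckhoff and P.~A.~Storm, \emph{Local rigidity of hyperbolic manifolds with geodesic boundary}, J. Topol. 5 (2012), 757--784.

\bibitem[LLRZ]{LLRZ} F.~Luo, Y.~Luo, Z.~Rao and X.~Zhao, \emph{Discrete uniformization of polyhedral surfaces}, arXiv:2608.22491.

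\bibitem[MST]{MST} D.~Monclair, J.-M.~Schlenker and N.~Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv:2310.12003.

\bibitem[Mo]{Mo} G.~D.~Mostow, \emph{Quasi-conformal mappings in $n$-space and the rigidity of hyperbolic space forms}, Publ. Math. Inst. Hautes \'Etudes Sci. 34 (1968), 53--104.

\bibitem[Ni]{Ni} P.~J.~Nicholls, \emph{The ergodic theory of discrete groups}, London Math. Soc. Lecture Note Ser. 143, Cambridge Univ. Press, 1989.

\bibitem[Ot]{Ot} J.-P.~Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana 8 (1992), 441--456.

\bibitem[Sc]{Sc} J.-M.~Schlenker, \emph{Hyperbolic manifolds with convex boundary}, Invent. Math. 163 (2006), 109--169.

\bibitem[SV]{SV} A.~Sisto and G.~Viaggi, \emph{Distinguishing Gromov--Thurston manifolds using algebraic Dehn fillings}, arXiv:2606.27074.

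\bibitem[Tu]{Tu} P.~Tukia, \emph{On quasiconformal groups}, J. Analyse Math. 46 (1986), 318--346.

\end{thebibliography}

\end{document}
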